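\documentclass[11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thms}{Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bn}{\mathbb{N}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fin}{\mathrm{Fin}}

\begin{document}

\title[Exotic groups from pathological submeasures]{Exotic and extremely amenable groups from pathological submeasures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the group $L_0(\ph,G)$ is extremely amenable for every pathological submeasure $\ph$ and every topological group $G$, amenable or not. For a suitable $\ph$ it also has no non-trivial weakly continuous representation on a Banach space not containing $\ell^1$. Consequently every SIN group embeds into an extremely amenable SIN group, and there is a non-trivial monothetic Polish group on which every continuous weakly almost periodic function is constant.
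\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $\ca$ be an algebra of subsets of a set $\Omega$. A \textit{submeasure} is a monotone and subadditive function $\ph\colon\ca\to[0,1]$ with $\ph(\varnothing)=0$ and $\ph(\Omega)=1$. It is \textit{pathological} if $0$ is the only finitely additive measure $\mu$ with $0\leq\mu\leq\ph$. For a Hausdorff topological group $G$, let $S(\ph,G)$ be the group, under pointwise multiplication, of all maps $\Omega\to G$ which take finitely many values and have their fibres in $\ca$. The sets
\[N(U,\eps):=\big\{x\ \big|\ \ph(\{\omega\mid x(\omega)\notin U\})<\eps\big\},\]
where $U$ is an identity neighbourhood of $G$ and $\eps>0$, form a neighbourhood basis at the identity for a group topology. We write $L_0(\ph,G)$ for the Ra\u{\i}kov completion of the Hausdorff quotient of $S(\ph,G)$. The constant maps form a copy of $G$ in it.

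Our starting point is the group $A(q)$ of Carderi and Thom \cite{CT}, a completed limit of finite special linear groups in the rank metric. It has a bi-invariant metric, it is extremely amenable, it has no non-trivial unitary representation, and for odd $q$ it contains a discrete non-abelian free group. Carderi and Thom point out that this seems to be the first non-amenable discrete subgroup of an amenable Polish group with a bi-invariant metric, and they ask about representations on reflexive spaces. Two general questions lie behind this example. Which groups are subgroups of amenable groups with a bi-invariant metric? And which groups can fail to act on reflexive spaces?

We prove the following. All Banach spaces are real; a complex space is regarded as a real one.

\begin{thms}
Let $G$ be any Hausdorff topological group.
\begin{enumerate}
\item If $\ph$ is pathological, then $L_0(\ph,G)$ is extremely amenable. If $\ph$ is not pathological, then $L_0(\ph,G)$ is amenable if and only if $G$ is.
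\item If $\ph$ is pathological, then every continuous isometric action of $L_0(\ph,G)$ on a Banach space of non-trivial type is trivial.
\item There is a pathological submeasure $\psi$ on a countable algebra, independent of $G$, such that every weakly continuous representation of $L_0(\psi,G)$ on a Banach space not containing $\ell^1$ is trivial, and every continuous weakly almost periodic function on $L_0(\psi,G)$ is constant.
\end{enumerate}
\end{thms}

A topological group is \textit{SIN} if its identity has a basis of conjugation invariant neighbourhoods. A metrizable group is SIN exactly when it has a compatible bi-invariant metric. As in \cite{CT}, a subgroup of a metric group of diameter $1$ is \textit{$1$-discrete} if its distinct elements are at distance $1$.

\begin{corA}
Every Hausdorff SIN group $G$ is a topological subgroup of an extremely amenable SIN group which satisfies the same laws as $G$ and has no non-trivial weakly continuous representation on a Banach space not containing $\ell^1$. The larger group can be chosen Polish if $G$ is second countable, and any compatible bi-invariant metric $d\leq1$ on $G$ extends to it. In particular, every countable group is a $1$-discrete subgroup of an extremely amenable Polish group with a bi-invariant metric.
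\end{corA}

\begin{corB}
There is a non-trivial monothetic, hence abelian, Polish group on which every continuous weakly almost periodic function is constant. It has no non-trivial weakly continuous representation on a reflexive space, or on any Banach space not containing $\ell^1$.
\end{corB}

\subsection*{Representability on Banach spaces}

By a \textit{representation} we mean a homomorphism $\pi$ into the group of bounded invertible operators of a Banach space $X$. It is \textit{weakly continuous} if the functions $x\mapsto\lambda(\pi(x)\xi)$ are continuous for all $\xi\in X$ and $\lambda\in X^*$. A bounded function on a group is \textit{weakly almost periodic} if its right translates form a relatively weakly compact set for the supremum norm.

Groups without non-trivial continuous unitary representations are called \textit{exotic}. Herer and Christensen \cite{HC} constructed pathological submeasures and obtained the first exotic groups, of the form $L_0(\ph,\br)$. Schneider and Solecki \cite{SS2} proved that $L_0(\ph,G)$ is exotic for all pathological $\ph$ and all $G$; part (2) of the theorem extends this, with a different proof. Schneider and Thom \cite{ST} recently extended the exoticness of $A(q)$ to the unit groups of all non-discrete irreducible continuous rings.

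Megrelishvili \cite{Me1} showed that the group of increasing homeomorphisms of $[0,1]$ has only constant continuous weakly almost periodic functions. Whether an abelian group can have this property is a question of Glasner and Megrelishvili, see \cite{Me2,GM}. Ferri and Galindo \cite{FG} showed that the additive group of $c_0$ does not embed into the isometry group of a reflexive space, but this group has many characters. Corollary B answers the question. Its last assertion fails for Megrelishvili's group, which is representable on a space not containing $\ell^1$, see \cite{GM}.

\subsection*{Amenability of $L_0$-groups and SIN groups}

A topological group is \textit{extremely amenable} if it fixes a point whenever it acts continuously on a non-empty compact Hausdorff space. It is \textit{amenable} if there is a left invariant mean on the space of those bounded functions $f$ for which $\sup_g|f(ug)-f(g)|\to0$ as $u\to1$.

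Extreme amenability of $L_0$-groups goes back to Herer and Christensen and, for measures, to Glasner \cite{Gl} and to Furstenberg and Weiss. It was developed further by Pestov \cite{Pe1}, Farah and Solecki \cite{FS}, Sabok \cite{Sa}, Pestov and Schneider \cite{PS}, and Schneider and Solecki \cite{SS1}. In all these results the group $G$ is amenable, and for the Lebesgue measure this is necessary \cite{PS}. Part (1) of the theorem says that the pathological submeasures are exactly those for which no hypothesis on $G$ is needed.

Every topological group embeds into an extremely amenable one \cite{Pe1}, but the isometry groups used for this are not SIN. The corresponding question for SIN groups is, as far as we know, due to Pestov, see \cite{Pe2}. It is answered by Corollary A.

\subsection*{Method and open problems}

All three parts rest on one idea. We write down a system of equations which has no solution in $G$, but whose sparse subsystems do. At each point of $\Omega$ we solve one such subsystem. Pathology allows us to arrange that each single equation fails only on a set of small submeasure, although at each point most equations are ignored.

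The following questions are not settled here.
\begin{itemize}
\item Does part (3) hold for every pathological submeasure, in particular for the exhaustive one of Talagrand \cite{Ta}?
\item Does the unitary group of the hyperfinite II$_1$-factor contain a discrete non-abelian free group \cite{CT,ACTT}? Our groups are exotic, so Corollary A says nothing about this case.
\end{itemize}

\section{Small sets which cover most points}

For $x,y\in S(\ph,G)$ we set
\[\rho(x,y):=\ph(\{\omega\mid x(\omega)\neq y(\omega)\}).\]
This is a bi-invariant pseudometric, and every neighbourhood of a point of $S(\ph,G)$ contains a $\rho$-ball around that point. Since $S(\ph,G)$ has dense image in $L_0(\ph,G)$, it is enough to prove the statements about fixed points, actions, representations and continuous functions for $S(\ph,G)$.

We use pathology through the following lemma, which goes back to Christensen \cite{Ch}. We include the proof.

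\begin{lem}\label{lem:random}
Let $\ph$ be pathological and let $\eps,\eta>0$. There is a random set $A\in\ca$, taking finitely many values, such that always $\ph(A)<\eps$ and such that $\bp(\omega\notin A)\leq\eta$ for every $\omega\in\Omega$.
\end{lem}

\begin{proof}
On the space of real $\ca$-simple functions consider the sublinear functional
\[p(h):=\inf\Big\{\sum_i\lambda_i\ph(A_i)\ \Big|\ \lambda_i\geq0,\ A_i\in\ca,\ \sum_i\lambda_i1_{A_i}\geq h\Big\},\]
where the sums are finite. By the Hahn--Banach theorem there is a linear functional $\mu\leq p$ with $\mu(1)=p(1)$. It is positive, since $p(h)=0$ for $h\leq0$, and $\mu(1_B)\leq\ph(B)$ for all $B\in\ca$. Hence $p(1)=0$.

Choose $T>0$ with $e^{-T}\leq\eta/2$, and then $\lambda_i$ and $A_i$ with $\sum_i\lambda_i1_{A_i}\geq1$ and $T\sum_i\lambda_i\ph(A_i)\leq\eps\eta/2$. Select each $i$ independently with probability $1-e^{-T\lambda_i}\leq T\lambda_i$, and let $A'$ be the union of the selected sets. Each point is missed with probability at most $e^{-T}$. The expectation of $\ph(A')$ is at most $\eps\eta/2$, so $\bp(\ph(A')\geq\eps)\leq\eta/2$. Put $A:=A'$ if $\ph(A')<\eps$, and $A:=\varnothing$ otherwise.
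\end{proof}

\section{Extreme amenability}

\subsection{A Ramsey property}

The next proposition is the main step for parts (1) and (2). Its proof adapts the deletion method by which Erd\H{o}s and Hajnal \cite{EH} obtained hypergraphs of large girth and large chromatic number. For extreme amenability only graphs without edges are needed.

\begin{prop}\label{prop:ramsey}
Let $\ph$ be pathological, let $F\subset S(\ph,G)$ be finite and non-empty, let $\eps>0$ and let $m,d\geq1$ be integers. There is $N$ with the following property. For every finite graph $(W,E)$ with at least $N$ vertices and all degrees at most $d$, there are elements $x_w\in S(\ph,G)$, $w\in W$, such that:
\begin{enumerate}
\item[(a)] $\rho(x_u,x_v)<\eps$ for every edge $uv\in E$;
\item[(b)] for every $W'\subset W$ with $|W'|\geq|W|/m$ there are $y\in S(\ph,G)$ and vertices $w_s\in W'$, $s\in F$, with $\rho(sy,x_{w_s})<\eps$ for all $s\in F$.
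\end{enumerate}
\end{prop}

\begin{proof}
Put $q:=|F|$ and $D:=16m^q$. Choose $\eta>0$ with $d\eta\leq1/2$ and $2Dq^2\eta\leq1/2$, and let $A$ be the random set of Lemma \ref{lem:random}. The values of $A$ and the fibres of the elements of $F$ generate a finite subalgebra of $\ca$. Let $N$ be the number of its atoms.

Let $(W,E)$ be as in the statement, with $n:=|W|\geq N$, and let $I:=\{1,\dots,Dn\}$. We make the following independent random choices:
\begin{itemize}
\item a copy $A_e$ of $A$ for each $e\in E$, and a copy $A_a$ of $A$ for each $a\in I$;
\item a uniformly distributed vertex $w(a,s)\in W$ for each $a\in I$ and $s\in F$.
\end{itemize}
We want to solve the equations
\begin{equation}\label{eq:system}\tag{$\star$}
x_u=x_v\ \text{ outside } A_{uv}\quad(uv\in E),\qquad sy_a=x_{w(a,s)}\ \text{ outside }A_a\quad(s\in F)
\end{equation}
for all but a few indices $a\in I$.

\smallskip
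\textit{There are few obstructions.} Let $P$ be an atom. Call an edge $e$ \textit{active} at $P$ if $P\cap A_e=\varnothing$, and an index $a$ active at $P$ if $P\cap A_a=\varnothing$. For fixed $P$ these events are independent, and each has probability at most $\eta$. A \textit{circuit} at $P$ of length $\ell\geq1$ consists of
\begin{itemize}
\item distinct indices $a_1,\dots,a_\ell$ which are active at $P$,
\item elements $s_i\neq t_i$ of $F$ for $1\leq i\leq\ell$,
\item pairwise vertex-disjoint self-avoiding paths $\gamma_1,\dots,\gamma_\ell$ in $(W,E)$, possibly of length zero, all of whose edges are active at $P$,
\end{itemize}
such that $\gamma_i$ leads from $w(a_i,t_i)$ to $w(a_{i+1},s_{i+1})$, where $i+1$ is read modulo $\ell$.

There are at most $(Dnq^2)^\ell$ choices for the triples $(a_i,s_i,t_i)$, and there are at most $nd^j$ paths of length $j$. For a given choice of triples and disjoint paths, the edges of the paths are distinct. The $2\ell$ vertices $w(a_i,s_i),w(a_i,t_i)$ are independent, so they take their prescribed values with probability $n^{-2\ell}$. The expected number of circuits at $P$ of length $\ell$ is therefore at most
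\[(Dnq^2\eta)^\ell\Big(n\sum_{j\geq0}(d\eta)^j\Big)^{\ell}n^{-2\ell}\leq(2Dq^2\eta)^\ell\leq2^{-\ell}.\]
Summing over $\ell$ and $P$, the expected number of all circuits is at most $N$. With probability at least $1/2$ there are at most $2N$ circuits.

\smallskip
\textit{Large sets contain many tuples.} Let $W'\subset W$ with $|W'|\geq n/m$. The number of $a\in I$ such that $w(a,s)\in W'$ for all $s\in F$ is binomially distributed with mean at least $Dnm^{-q}=16n$. By Chernoff's inequality it is at most $8n$ with probability at most $e^{-2n}$. There are at most $2^n$ sets $W'$, and $2^ne^{-2n}<1/2$.

We may thus fix an outcome with at most $2N$ circuits in which every such $W'$ contains the vertices $w(a,s)$, $s\in F$, for more than $8n$ indices $a$. Discard one index from each circuit and let $I'$ be the set of remaining indices. Since $2N<8n$, every such $W'$ still contains the vertices $w(a,s)$, $s\in F$, for some $a\in I'$.

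\smallskip
\textit{Solving the equations.} Fix an atom $P$. The connected components of the graph on $W$ formed by the edges active at $P$ will be called clusters. Let $T_P$ be the bipartite multigraph whose nodes are the clusters and the indices $a\in I'$ active at $P$, and in which, for each $s\in F$, an edge labelled $s$ joins $a$ to the cluster of $w(a,s)$. A cycle in $T_P$, including one formed by two parallel edges, passes through distinct indices and distinct clusters. It would therefore give a circuit with all its indices in $I'$. Hence $T_P$ is a forest.

Each $s\in F$ has a constant value $s(P)\in G$ on $P$. Assign $1\in G$ to one node of each tree of $T_P$ and proceed outwards. This gives elements $x_C(P)\in G$ and $y_a(P)\in G$ with
\[s(P)\,y_a(P)=x_C(P)\]
whenever an edge labelled $s$ joins $a$ to the cluster $C$. Put $x_w(P):=x_C(P)$ for $w\in C$, and $y_a(P):=1$ if $a\in I'$ is not active at $P$.

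Doing this for all atoms defines $x_w,y_a\in S(\ph,G)$ which satisfy \eqref{eq:system} for all edges and all $a\in I'$. As all the sets $A_e$ and $A_a$ have submeasure less than $\eps$, both (a) and (b) follow.
\end{proof}

\subsection{Fixed points}

We can now prove part (1) of the theorem.

\begin{thm}\label{thm:ea}
If $\ph$ is pathological, then $L_0(\ph,G)$ is extremely amenable.
\end{thm}

\begin{proof}
Let $S(\ph,G)$ act continuously on a non-empty compact Hausdorff space $K$. Let $F\subset S(\ph,G)$ be a finite set containing $1$, let $h\colon K\to\br^k$ be continuous, and let $\theta>0$. We claim that the closed set
\[\{z\in K\mid \|h(sz)-h(z)\|_\infty\leq3\theta\ \text{ for all }s\in F\}\]
is non-empty. These sets then have the finite intersection property, and a point in all of them is fixed.

By compactness there is $\eps>0$ such that $\|h(xz)-h(z)\|_\infty<\theta$ for all $z\in K$ whenever $\rho(x,1)<\eps$. Partition $K$ into sets $K_1,\dots,K_m$ whose images under $h$ have diameter at most $\theta$. Apply Proposition \ref{prop:ramsey} to a large graph without edges, and fix $z_0\in K$. For some $i$, the set $W':=\{w\mid x_wz_0\in K_i\}$ has at least $|W|/m$ elements. Let $y$ and $w_s$ be given by (b), and put $z:=yz_0$. Then
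\[sz=(syx_{w_s}^{-1})\,x_{w_s}z_0\quad\text{and}\quad\rho(syx_{w_s}^{-1},1)<\eps,\]
so $h(sz)$ is within $\theta$ of a point of $h(K_i)$ for every $s\in F$. Since $1\in F$, the claim follows.
\end{proof}

The remaining half of part (1) is a standard argument, used for the Lebesgue measure in \cite{PS}.

\begin{prop}\label{prop:converse}
If $\ph$ is not pathological, then $L_0(\ph,G)$ is amenable if and only if $G$ is amenable.
\end{prop}

\begin{proof}
The maps which are measurable for a fixed finite subalgebra form a continuous image of a finite power of $G$, and these subgroups have a directed dense union. So $L_0(\ph,G)$ is amenable if $G$ is.

Conversely, let $\mu\leq\ph$ be a non-zero finitely additive measure. For a bounded function $f$ on $G$, define
\[\tilde f(x):=\frac1{\mu(\Omega)}\int f(x(\omega))\,d\mu(\omega),\qquad x\in S(\ph,G).\]
If $|f(ug)-f(g)|\leq\theta$ for all $u\in U$ and $g\in G$, then
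\[|\tilde f(vx)-\tilde f(x)|\leq\theta+2\eps\|f\|_\infty/\mu(\Omega)\qquad\text{for all } v\in N(U,\eps)\text{ and all }x.\]
Hence, if $f$ is uniformly continuous in the sense of the introduction, then so is $\tilde f$, and it extends to $L_0(\ph,G)$. The map $f\mapsto\tilde f$ is linear, positive and unital, and it commutes with left translation by elements of $G$. Composing it with an invariant mean of $L_0(\ph,G)$ gives an invariant mean of $G$.
\end{proof}

\section{No non-trivial representations}

\subsection{Spaces of non-trivial type}

For part (2) we feed expanders into Proposition \ref{prop:ramsey}, in the spirit of Gromov's obstruction to coarse embeddings. We need the following theorem of Lafforgue \cite{La}; see also \cite{MN} for this formulation.

\begin{thm}[Lafforgue]\label{thm:lafforgue}
There are finite connected graphs $(W_j,E_j)$ of uniformly bounded degree, with $|W_j|\to\infty$, which have the following property. For every Banach space $X$ of non-trivial type there is $C>0$ such that, for all $j$ and all $f\colon W_j\to X$,
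\[\frac1{|W_j|^2}\sum_{u,v\in W_j}\|f(u)-f(v)\|^2\leq\frac{C}{|E_j|}\sum_{uv\in E_j}\|f(u)-f(v)\|^2.\]
\end{thm}

\begin{proof}[Proof of part (2)]
Let $S(\ph,G)$ act continuously by isometries on a space $X$ of non-trivial type. Fix $\xi\in X$, $g\in S(\ph,G)$ and $\theta>0$. By continuity there is $\eps>0$ such that $\rho(x,x')<\eps$ implies
\[\|x^{-1}\xi-x'^{-1}\xi\|=\|x'x^{-1}\xi-\xi\|\leq\theta.\]
Apply Proposition \ref{prop:ramsey} with $F=\{1,g\}$ and $m=2$ to a sufficiently large graph $(W,E)$ from Theorem \ref{thm:lafforgue}, and put $f(w):=x_w^{-1}\xi$. By (a), there is a vertex $u$ for which the mean of $\|f(u)-f(v)\|^2$ over $v\in W$ is at most $C\theta^2$. So
\[W':=\{v\in W\mid\|f(u)-f(v)\|\leq\sqrt{2C}\,\theta\}\]
contains at least half of the vertices. By (b), there is $y$ such that each of $y^{-1}\xi$ and $y^{-1}g^{-1}\xi$ is within $\theta$ of a point of $f(W')$. Hence
\[\|\xi-g^{-1}\xi\|=\|y^{-1}\xi-y^{-1}g^{-1}\xi\|\leq(2+2\sqrt{2C})\,\theta.\]
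Since $\theta$ was arbitrary, $g$ fixes $\xi$.
\end{proof}

\subsection{The submeasure $\psi$}

A reflexive space can contain every finite metric space, so finite configurations cannot give part (3). Kalton \cite{Ka} overcame the same difficulty for embeddings of $c_0$ by using graphs on $k$-tuples of integers with $k$ large. We use a tree of depth $k$, in which the sequence offered at each level depends on the choices made at the earlier levels.

Let $\Fin$ be the set of finite subsets of $\bn$, and put $V_j:=\Fin^{j-1}\times\bn$ for $j\geq1$. Fix $k\geq1$ and define
\[\Omega_k:=\{(j,Z)\mid 1\leq j\leq k,\ Z\subset V_j\text{ finite}\}.\]
For $1\leq j\leq k$ and $v\in V_j$ let
\[C_k(v):=\{(j,Z)\in\Omega_k\mid v\in Z\}.\]
A \textit{branch} of length $k$ is a sequence $r=(O_1,n_1,\dots,O_k,n_k)$ with $O_j\in\Fin$ and $n_j\in\bn$, such that either $n_j\notin O_j$ for all $j$, or $n_j\in O_j$ for all $j$. We say that $r$ has \textit{type} $0$ in the first case and type $1$ in the second. Put
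\[v_j(r):=(O_1,\dots,O_{j-1},n_j)\in V_j,\qquad C(r):=\bigcup_{j=1}^kC_k(v_j(r)).\]
The union is disjoint, since its terms have different first coordinates. Finally, let $A(r):=C(r)$ if $r$ has type $0$, and $A(r):=\Omega_k\setminus C(r)$ if $r$ has type $1$.

\begin{lem}\label{lem:cover}
If $R$ is a set of at most $k$ branches of length $k$, then the sets $A(r)$, $r\in R$, do not cover $\Omega_k$.
\end{lem}

\begin{proof}
We may assume $R\neq\varnothing$. For $0\leq j\leq k$ let $c_j$ be the number of distinct sequences $(O_1,\dots,O_j)$ occurring in members of $R$. Then $1=c_0\leq c_1\leq\dots\leq c_k\leq k$, so $c_{j-1}=c_j$ for some $j\geq1$. For this $j$, the set $O_j$ of a member of $R$ is determined by its sets $O_1,\dots,O_{j-1}$. Hence $v_j(r)$ determines both $O_j$ and $n_j$, and so it determines the type of $r\in R$.

Put $Z:=\{v_j(r)\mid r\in R\text{ has type }1\}$. For $r\in R$, we have $(j,Z)\in C(r)$ if and only if $v_j(r)\in Z$, and this holds if and only if $r$ has type $1$. Thus $(j,Z)$ lies in none of the sets $A(r)$.
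\end{proof}

Let $\Omega:=\prod_{k\geq1}\Omega_k$, and identify a subset of $\Omega_k$ with its preimage in $\Omega$. Let $\ca$ be the countable algebra generated by all the sets $C_k(v)$. For $B\in\ca$ define
\[\psi(B):=\min\Big(1,\ \inf\sum_{r\in R}\frac1{\mathrm{length}(r)}\Big),\]
where the infimum is over all finite sets $R$ of branches with $B\subset\bigcup_{r\in R}A(r)$, and is $\infty$ if there is none. Clearly $\psi$ is monotone and subadditive, $\psi(\varnothing)=0$, and
\begin{equation}\label{eq:small}\tag{$\star\star$}
\psi(A(r))\leq1/k\quad\text{for every branch $r$ of length $k$.}
\end{equation}
If the sum over $R$ is less than $1$, then for each $k$ the set $R$ has fewer than $k$ branches of length $k$. Applying Lemma \ref{lem:cover} in each coordinate, we find a point of $\Omega$ which is not covered. So $\psi(\Omega)=1$, and $\psi$ is a submeasure.

\subsection{Spaces not containing $\ell^1$}

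For a bounded function $f$ on a group, write $(R_xf)(y):=f(yx)$. Then $x\mapsto R_x$ is a homomorphism into the linear isometries for the supremum norm. A bounded sequence $(f_n)$ in a Banach space is an \textit{$\ell^1$-sequence} if there is $c>0$ with $\|\sum_nu_nf_n\|\geq c\sum_n|u_n|$ for all finitely supported $u\colon\bn\to\br$.

\begin{lem}\label{lem:convex}
Let $(f_n)$ be a bounded sequence, no tail of which is an $\ell^1$-sequence, and let $\theta>0$. There are probability measures $\alpha,\beta$ on $\bn$ with disjoint finite supports such that $\|\sum_n(\alpha(n)-\beta(n))f_n\|\leq\theta$.
\end{lem}

\begin{proof}
Write $Tu:=\sum_nu_nf_n$. By hypothesis there are $u,u'$ with disjoint finite supports such that $\|u\|_1=\|u'\|_1=1$ and $\|Tu\|,\|Tu'\|\leq\theta/2$. Choose real numbers $b,b'$ with $|b|+|b'|=2$ such that the entries of $bu+b'u'$ have sum zero. This vector has $\ell^1$-norm $2$, and its image under $T$ has norm at most $\theta$. Take its positive and negative parts.
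\end{proof}

\begin{prop}\label{prop:l1}
Let $f\colon S(\psi,G)\to\br$ be bounded, continuous and not constant. Then some sequence of right translates of $f$ is an $\ell^1$-sequence.
\end{prop}

\begin{proof}
Suppose that there is no such sequence, and let $g\in S(\psi,G)$. We show that $f(g)=f(1)$. For $B\in\ca$ let $g_B$ be the map which equals $g$ on $B$ and $1$ elsewhere. The elements $g_B$ commute with each other, and $g_Bg_{B'}=g_{B\cup B'}$ if $B$ and $B'$ are disjoint.

Fix $k\geq1$. We choose $O_1,\dots,O_k\in\Fin$ recursively. Given $O_1,\dots,O_{j-1}$, put
\[x_{j,n}:=g_{C_k(O_1,\dots,O_{j-1},n)},\qquad n\in\bn.\]
Lemma \ref{lem:convex}, applied to the sequence $(R_{x_{j,n}}f)_n$, gives probability measures $\alpha_j,\beta_j$ with disjoint finite supports such that the operators
\[P_j:=\sum_n\alpha_j(n)R_{x_{j,n}},\qquad Q_j:=\sum_n\beta_j(n)R_{x_{j,n}}\]
satisfy $\|P_jf-Q_jf\|_\infty\leq k^{-2}$. Let $O_j$ be the support of $\beta_j$.

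The operators $P_1,Q_1,\dots,P_k,Q_k$ are commuting contractions. Exchanging one factor at a time, we get
\[|(P_1\cdots P_kf)(1)-(Q_1\cdots Q_kf)(1)|\leq\sum_{j=1}^k\|P_jf-Q_jf\|_\infty\leq\frac1k.\]

The number $(P_1\cdots P_kf)(1)$ is a convex combination of values $f(x_{1,n_1}\cdots x_{k,n_k})$, where each $n_j$ is in the support of $\alpha_j$. In this case $r=(O_1,n_1,\dots,O_k,n_k)$ is a branch of type $0$. The product $x_{1,n_1}\cdots x_{k,n_k}=g_{C(r)}$ differs from $1$ only on $A(r)$, so by \eqref{eq:small} it is within $\rho$-distance $1/k$ of $1$.

In the same way, $(Q_1\cdots Q_kf)(1)$ is a convex combination of values $f(g_{C(r)})$, where $r$ is a branch of type $1$. Now $g_{C(r)}$ differs from $g$ only on $A(r)$, so it is within $\rho$-distance $1/k$ of $g$.

Let $k\to\infty$. Since $f$ is continuous at $1$ and at $g$, we obtain $f(1)=f(g)$.
\end{proof}

\begin{proof}[Proof of part (3)]
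A relatively weakly compact set contains no $\ell^1$-sequence. So Proposition \ref{prop:l1} shows that continuous weakly almost periodic functions are constant.

Let $\pi$ be a weakly continuous representation of $S(\psi,G)$ on a space $X$ not containing $\ell^1$. Assume first that $\pi$ is uniformly bounded. For $\lambda\in X^*$, the formula $(T\xi)(y):=\lambda(\pi(y)\xi)$ defines a bounded linear map from $X$ to the bounded continuous functions, and $R_xT\xi=T\pi(x)\xi$. If $(R_{x_n}T\xi)_n$ were an $\ell^1$-sequence, then so would be $(\pi(x_n)\xi)_n$. By Proposition \ref{prop:l1}, $T\xi$ is therefore constant for all $\lambda$ and $\xi$, and $\pi$ is trivial.

It follows that $\psi$ is pathological. Indeed, let $\mu\leq\psi$ be a finitely additive measure, and let $H$ be the Hilbert space obtained from the real simple functions and the semi-inner product $\int\xi\xi'\,d\mu$. The group $S(\psi,\{\pm1\})$ acts on $H$ by multiplication, isometrically and continuously. The constant $-1$ acts as minus the identity. As the action is trivial, $H=0$ and $\mu=0$.

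It remains to see that every weakly continuous representation $\pi$ is uniformly bounded. If $\rho(x_n,1)\to0$, then $\pi(x_n)$ tends to the identity in the weak operator topology, so the sequence $(\pi(x_n))$ is bounded by the uniform boundedness principle. Hence there are $\eps>0$ and $M$ such that $\|\pi(x)\|\leq M$ whenever $\rho(x,1)<\eps$. By Lemma \ref{lem:random} with $\eta=1/2$, the set $\Omega$ has a finite partition $B_1,\dots,B_t$ with $\psi(B_i)<\eps$. Every $g$ is the product $g_{B_1}\cdots g_{B_t}$, and so $\|\pi(g)\|\leq M^t$.
\end{proof}

\begin{rem}
Some restriction on the space is necessary. Every Hausdorff topological group acts faithfully, isometrically and continuously on its space of bounded uniformly continuous functions.
\end{rem}

\section{SIN groups and monothetic groups}

We finish by deriving the two corollaries, with $\psi$ the submeasure constructed above.

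\begin{proof}[Proof of Corollary A]
Put $L:=L_0(\psi,G)$. By parts (1) and (3) of the theorem, $L$ is extremely amenable and has no non-trivial weakly continuous representation on a space not containing $\ell^1$. Since $\psi(\Omega)=1$, a constant map lies in $N(U,1/2)$ exactly when its value lies in $U$. So the constants form a topological copy of $G$.

If $U$ is conjugation invariant, then so is $N(U,\eps)$. Hence $S(\psi,G)$ and its completion $L$ are SIN. A law of $G$ holds in the subgroup $S(\psi,G)$ of $G^\Omega$, and by continuity it holds in $L$. If $G$ is second countable, then $S(\psi,G)$ is first countable and, as $\ca$ is countable, separable. In that case $L$ is Polish.

Finally, let $d\leq1$ be a compatible bi-invariant metric on $G$. Then
\[\tilde d(x,y):=\inf_{t\geq0}\Big(t+\psi\big(\{\omega\mid d(x(\omega),y(\omega))>t\}\big)\Big)\]
is a bi-invariant pseudometric on $S(\psi,G)$. It is bounded by $1$, induces the topology, and agrees with $d$ on the constants. It extends to a compatible complete bi-invariant metric on $L$. For the last assertion, give a countable group the metric with values $0$ and $1$.
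\end{proof}

\begin{proof}[Proof of Corollary B]
Let $\bt$ be the circle group. The group $L:=L_0(\psi,\bt)$ is Polish and contains $\bt$. By part (3), it only remains to show that $L$ has a dense cyclic subgroup. We use the usual Baire category argument, cf.\ \cite{Gl}.

The finite subalgebras of $\ca$ give continuous homomorphisms from finite-dimensional tori to $L$, whose images have a directed dense union. Let $U,V\subset L$ be non-empty open sets. Some such torus has an image meeting both. The topological generators of a torus are dense in it, so there is $x\in V$ with a power in $U$. Thus the open set of elements having a power in $U$ is dense. Letting $U$ run through a countable basis and applying Baire's theorem, we find an element whose powers are dense in $L$.
\end{proof}

\begin{rem}
Taking $G=\br$ or $G=\{\pm1\}$ in part (3), we also obtain a non-trivial complete metrizable topological vector space, and a non-trivial Polish group of exponent two, on which all continuous weakly almost periodic functions are constant.
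\end{rem}

\end{document}
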